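\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{dfn}[thm]{Definition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{THM}{Theorem}
\renewcommand{\theTHM}{\Alph{THM}}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\B}{\mathbb B}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\g}{\mathfrak g}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\numberwithin{equation}{section}

\begin{document}
\title{Numerical Bogomolov sheaves and Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

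\begin{abstract}
A codimension one foliation whose conormal bundle has numerical dimension one is either a fibration or comes from a quotient of a polydisc. We prove a counterpart in every codimension $p$. If a foliation on a projective manifold has a dense leaf, and if its conormal determinant is the sum of an effective divisor and a nef class of numerical dimension $p$, then up to a finite cover it is the pull-back of a tautological foliation on a Shimura variety. No assumption is made on its singularities. The proof goes through a classification of transversely Hermitian symmetric foliations. This rests on an extension of the theorem of Corlette and Simpson: a Zariski dense representation of a quasi-projective fundamental group in a simple group $G$ comes from a Shimura variety, unless it factors through a variety of dimension less than the dual Coxeter number of $G$.
\end{abstract}

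\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Campana's special manifolds \cite{Cam} are those on which no rank one subsheaf $L\subset\Omega^p_X$, $p>0$, has Kodaira dimension $p$. Following Wu \cite{Wu}, one calls $L$ a \emph{numerical Bogomolov sheaf} when its numerical dimension $\nu(L)$ is equal to $p$. This is the largest possible value \cite[Th\'eor\`eme 3.2.12]{BouT}.

For $p=1$ these sheaves are completely understood, thanks to Touzet \cite{Tou13,Tou16} and to Pereira, Rousseau and Touzet \cite{PRT}. The kernel of $L$ is a foliation, and it is either a fibration or the pull-back of a tautological foliation on an irreducible quotient of a polydisc. The main results of \cite{PRT} are deduced from this description, and its last section points to the lack of such a structure theorem as the obstacle in higher degree. Claudon and Touzet \cite{ClT} then obtained a decomposition theorem for smooth transversely K\"ahler foliations with quasi-negative Ricci curvature, and they expect a singular version of it to hold.

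In this paper we show that Shimura varieties play in every codimension the role of polydisc quotients. Let $\F$ be a possibly singular foliation of codimension $p$ on a projective manifold $X$, and let $L=\det N^*_\F$. We say that $L$ \emph{has a nef model} if, after replacing $(X,\F)$ by a smooth projective birational model,
\begin{equation}\label{E:model}
c_1(L)=P+\{N\},\qquad P\ \text{nef},\quad P^p\neq0,\quad N\ \text{an effective $\R$-divisor}.
\end{equation}
Then $\nu(L)=p$. Conversely, if $\nu(L)=p$, then \eqref{E:model} holds whenever $L$ is nef, and it always holds for $p=1$ \cite{Tou13}.

\begin{THM}\label{THM:A}
Let $\F$ be a foliation of codimension $p\geq1$ on a projective manifold $X$ such that $\det N^*_\F$ has a nef model. There is a dense Zariski open set $U\subset X$ on which one of the following holds.
\begin{enumerate}
\item The foliation $\F$ has a non-constant real analytic first integral.
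\item There are a finite \'etale cover $U'\to U$ and a morphism $\Psi:U'\to(\B\times\B')/\Gamma$ to a Shimura variety, with $\dim\B=p$, such that the pull-back of $\F$ to $U'$ is $\Psi^*\G$. Here $\G$ is the tautological foliation defined by the projection to $\B$.
\end{enumerate}
In particular, {\rm(2)} holds as soon as one leaf of $\F$ is dense in the Euclidean topology.
\end{THM}

For smooth minimal foliations the numerical dimension alone suffices.

\begin{THM}\label{THM:B}
Let $\F$ be a smooth foliation of codimension $p\geq1$ on a projective manifold $X$, all of whose leaves are dense. If $\nu(\det N^*_\F)=p$, then on a finite \'etale cover of $X$ the foliation is the pull-back of a tautological foliation under a morphism to a Shimura variety.
\end{THM}

Both statements are deduced from the following classification, which is the analogue of \cite[Theorem D]{PRT} in arbitrary codimension. Nothing is assumed about the transverse structure at infinity.

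\begin{THM}\label{THM:C}
Let $\F$ be a transversely symmetric foliation on a quasi-projective manifold $U$, modelled on a bounded symmetric domain $\B$. Then $\B=\B_0\times\B_1$ and, on a finite \'etale cover of $U$, the foliations $\F_0$ and $\F_1$ defined by the two factors have the following properties.
\begin{enumerate}
\item The foliation $\F_0$ is algebraically integrable.
\item The foliation $\F_1$, with its transverse structure, is the pull-back of the tautological foliation under a morphism to a Shimura variety $(\B_1\times\B')/\Gamma$.
\end{enumerate}
\end{THM}

In codimension one, the polydisc is produced by the theorem of Corlette and Simpson on local systems of rank two \cite{CS,LPT}. We extend that theorem to all simple groups. Let $d(\rho)$ denote the Shafarevich dimension of a representation $\rho$. It is the least dimension of a variety through which $\rho$ factors, after passing to a finite cover of a Zariski open set.

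\begin{THM}\label{THM:D}
Let $U$ be a quasi-projective manifold and let $G$ be a simple complex algebraic group of adjoint type, with dual Coxeter number $h^\vee$. Let $\rho:\pi_1(U)\to G$ have Zariski dense image. If $d(\rho)\geq h^\vee$, then on a finite \'etale cover of $U$ the representation $\rho$ is the pull-back of a tautological representation under a morphism to an irreducible Shimura variety.
\end{THM}

For $G=\mathrm{PGL}_r$ the hypothesis reads $d(\rho)\geq r$, and it cannot be weakened (Remark \ref{R:sharp}).

Let us indicate what is taken from earlier work. Rigidity and integrality of $\rho$ follow from the factorization theorem of Zuo and Jost--Zuo \cite{Zuo,JZ}, by the strategy of \cite{Sim,CS}. The difficulty is that the Galois conjugates of $\rho$ might then underlie variations of Hodge structure of higher weight. This does not happen in rank two, and rank three was studied by Langer and Simpson \cite{LS}. We exclude it by mapping such a variation to the adjoint variety of $G$. The image is tangent to the contact structure, so the map has small rank, while the Ax--Schanuel theorem bounds its rank from below. The use of Ax--Schanuel against Hodge structures of high level goes back to Baldi, Klingler and Ullmo \cite{BKU}, and Khelifa \cite{Khe} obtained along these lines linear bounds for period images of level at least three. Legendrian variations of Hodge structure appear in \cite{CaT}. Our transverse K\"ahler--Einstein metric is a collapsing limit, in the spirit of \cite{ST}.

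We do not obtain a classification of all numerical Bogomolov sheaves. We do not prove that a nef model always exists, and we do not analyse case (1) of Theorem \ref{THM:A} further.

Section \ref{S:sym} contains the definitions and the facts from Hodge theory that we need. Theorems \ref{THM:D} and \ref{THM:C} are proved in Section \ref{S:rep}. In Section \ref{S:KE} we construct the transverse K\"ahler--Einstein metric, and in Section \ref{S:dense} we prove Theorems \ref{THM:A} and \ref{THM:B}.

\section{Transversely symmetric foliations}\label{S:sym}

Manifolds are connected and subvarieties are irreducible. Throughout, $U$ is a quasi-projective manifold, and $G$ is a simple complex group of adjoint type with Lie algebra $\g$ and Killing form $\kappa$.

\subsection{Transverse structures}

\begin{dfn}
A smooth foliation $\F$ on $U$ is \emph{transversely symmetric}, modelled on a bounded symmetric domain $\B$, if it is defined by local holomorphic submersions to $\B$ which differ on overlaps by elements of $\Aut(\B)$.
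\end{dfn}

Such a structure has a developing map $\tilde U\to\B$, which is a submersion, and a monodromy representation $\pi_1(U)\to\Aut(\B)$. On a finite \'etale cover the monodromy takes values in the identity component $\Aut^0(\B)$. Each irreducible factor of $\B$ then defines a transversely symmetric foliation, and $\F$ is their intersection.

\subsection{Tautological foliations}

Let $K$ be a totally real number field. Let $\mathbf G$ be an absolutely simple adjoint $K$-group which, at every real place $\sigma$, is compact or of Hermitian type, and which is not compact at all of them. Let $\B_\sigma$ be the corresponding bounded symmetric domain, or a point in the compact case. If $\Gamma\subset\mathbf G(K)$ is a torsion free arithmetic subgroup contained in the identity component at each real place, we call
\[
\Big(\prod_\sigma\B_\sigma\Big)\Big/\Gamma
\]
an \emph{irreducible Shimura variety}. We do not require $\Gamma$ to be a congruence subgroup. The embeddings $\Gamma\to\mathbf G_\sigma(\C)$ are its \emph{tautological representations}. A \emph{Shimura variety} is a finite product of irreducible ones. If its universal cover is written as a product $\B\times\B'$ of bounded symmetric domains, the projection to $\B$ defines a transversely symmetric foliation on it, called \emph{tautological}.

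\subsection{Hodge gradings}

\begin{dfn}
A \emph{Hodge grading} of $\rho:\pi_1(U)\to G$ consists of a $\rho$-invariant real form $\g_\R$ of $\g$ and of a real variation of Hodge structure of weight zero on the local system $\g_\R$, polarized by $-\kappa$. Its components $\g^k=\g^{k,-k}$ are required to satisfy $[\g^j,\g^k]\subset\g^{j+k}$. The \emph{level} is the largest $k$ with $\g^k\neq0$.
\end{dfn}

We write $F^k=\bigoplus_{j\geq k}\g^j$. In level zero, $\g_\R$ is compact. In level one, $\g_\R$ is the Lie algebra of the automorphism group of an irreducible bounded symmetric domain $\B$, and a Hodge grading amounts to an equivariant holomorphic map $\tilde U\to\B$.

We use the following standard facts.

\begin{enumerate}
\item[(H1)] The local system underlying a polarized variation of Hodge structure on $U$ is semisimple, and the Hodge components of a flat section are flat \cite{Sch,Del,SS}.
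\item[(H2)] The Hodge filtration consists of algebraic subbundles, for the algebraic structure in which the connection has regular singularities \cite{Sch,SS}.
\item[(H3)] A Zariski dense representation $\pi_1(U)\to G$ which is rigid, in the sense that its conjugacy class is open in $\mathrm{Hom}(\pi_1(U),G)$, has a Hodge grading \cite[\S4]{Sim}, \cite[\S10.2]{Moc}.
\end{enumerate}

A Zariski dense representation has at most one invariant real form, since two conjugations would differ by an automorphism of $\g$ commuting with $G$. It also has at most one Hodge grading. Indeed $\Ad\rho$ is irreducible, so by (H1) two gradings differ by a shift, and compatibility with the bracket forces the shift to vanish.

\begin{lemma}\label{L:dense}
Let $\F$ be transversely symmetric on $U$, modelled on an irreducible domain $\B$, with monodromy $\rho:\pi_1(U)\to\Aut^0(\B)$. Then $\rho$ is Zariski dense in the complexification $G$ of $\Aut^0(\B)$.
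\end{lemma}

\begin{proof}
The developing map is a Hodge grading of level one. As it is a submersion, the Higgs field $T_U\to\g^{-1}$ is onto. By (H1) the Zariski closure $H$ of the image of $\rho$ is reductive, so it is the stabilizer of its invariants in the tensor algebra of $\g$. These invariants have flat Hodge components, and so the Higgs field kills them. Thus the Lie algebra of $H$ contains $\g^{-1}$. Being real, it also contains $\g^1$, and these two spaces generate $\g$.
\end{proof}

\section{Pull-backs of tautological representations}\label{S:rep}

\subsection{Shafarevich dimension}

By the monodromy of a subvariety we mean the image under $\rho$ of the fundamental group of its smooth locus. By \cite[Theorem 4.1]{Kol}, there is a dominant rational map $\mathrm{sh}:U\dashrightarrow S$ which contracts a subvariety through a very general point if and only if its monodromy is finite. We set $d(\rho)=\dim S$. This number depends only on $\ker\rho$, and it can only increase when the kernel decreases.

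\begin{lemma}\label{L:normal}
Let $Y$ be a quasi-projective manifold and let $\rho:\pi_1(Y)\to G$ be Zariski dense. The monodromy of a subvariety through a very general point of $Y$ is either trivial or Zariski dense.
\end{lemma}

\begin{proof}
Stratifying Hilbert schemes, we obtain countably many smooth morphisms $\mathcal Y\to T$ of quasi-projective manifolds, together with morphisms $\mathcal Y\to Y$, with two properties. Each $\mathcal Y\to T$ is a topological fibre bundle with connected fibres, and every subvariety of $Y$ has a dense smooth open subset which is a fibre of one of them. Remove from $Y$ the closures of the images of the non-dominant $\mathcal Y$.

If $\mathcal Y\to Y$ is dominant, the image of $\pi_1(\mathcal Y)$ has finite index in $\pi_1(Y)$, so it is Zariski dense in $G$. It normalizes the monodromy of a fibre. The Zariski closure of this monodromy is therefore a normal subgroup of $G$.
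\end{proof}

\subsection{A Legendrian bound}

We use the Ax--Schanuel theorem in the form proved by Bl\'azquez-Sanz, Casale, Freitag and Nagloo. For period maps it is due to Bakker and Tsimerman \cite{BT}.

\begin{thm}[{\cite[Theorem A]{BCFN}}]\label{T:AS}
Let $\mathcal P\to Y$ be an algebraic principal $G$-bundle with a flat algebraic connection whose differential Galois group is $G$. Let $V\subset\mathcal P$ be a subvariety, and let $\mathcal V$ be an irreducible germ of the intersection of $V$ with a horizontal leaf. If $\dim V<\dim\mathcal V+\dim G$, then the projection of $\mathcal V$ lies in a subvariety of $Y$ over which the Galois group is a proper subgroup of $G$.
\end{thm}

Recall that the Galois group always contains the monodromy.

\begin{prop}\label{P:legendre}
Let $\rho:\pi_1(U)\to G$ be Zariski dense, with a Hodge grading of level $w\geq2$. Then $d(\rho)\leq h^\vee-2$.
\end{prop}

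\begin{proof}
Let $Y\to U$ be the bundle whose fibre at $x$ is the variety of Borel subalgebras contained in the parabolic subalgebra $F^0_x$. It is algebraic by (H2), and it has the same fundamental group as $U$. A Borel subalgebra stabilizes a unique line of $\g$, the highest root line. This gives an equivariant holomorphic map
\[
\psi:\tilde Y\longrightarrow G/H\subset\mathbb P(\g)
\]
to the adjoint variety, where $H$ is the stabilizer of the line $\C e=\psi(y_0)$ at a base point $y_0$. Let $r$ be the generic rank of $\psi$.

We first show that $r\leq h^\vee-2$. The adjoint variety has dimension $2h^\vee-3$ \cite{Wan}. It carries an invariant holomorphic contact structure, whose pull-back to $G$ is the kernel of the form $\kappa(e,g^{-1}dg)$. Let $F^\bullet$ be the Hodge filtration at $y_0$. The subspace $F^w$ is non-zero and stable under $F^0$, so it contains $e$.

The group $G$ acts transitively on the pairs formed by a filtration conjugate to $F^\bullet$ and a Borel subalgebra preserving it. Locally on $\tilde Y$ we can therefore choose a holomorphic map $g$ to $G$ such that the Hodge filtration is $gF^\bullet$ and $\psi=g\cdot\C e$. Griffiths transversality says that $[g^{-1}dg,F^k]\subset F^{k-1}$. Applying this to the grading element, which lies in $F^0$, we see that $g^{-1}dg$ takes values in $F^{-1}$. Since $w\geq2$, we have $\kappa(F^w,F^{-1})=0$. Hence $\psi$ is tangent to the contact distribution, and
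\[
r\leq\tfrac12(\dim G/H-1)=h^\vee-2 .
\]

We now show that $d(\rho)\leq r$. Let $\mathcal P\to Y$ be the flat principal bundle attached to $\rho$. Its Galois group is $G$. The map $\psi$ corresponds to an algebraic reduction $V\subset\mathcal P$ of the structure group to $H$, so $\dim V=\dim Y+\dim H$. Let $y\in Y$ be very general. The horizontal leaf through a point of $V$ above $y$ meets $V$ in a germ $\mathcal V$, which projects isomorphically onto the germ of the fibre of $\psi$ at $y$. So $\dim\mathcal V=\dim Y-r$. As $r<\dim G/H$, Theorem \ref{T:AS} applies.

Thus this fibre of $\psi$ lies in a subvariety $Y'$ whose monodromy is not Zariski dense. By Lemma \ref{L:normal} the monodromy of $Y'$ is trivial. The closure of the image of $Y'$ in $U$ then has finite monodromy, and it is contracted by $\mathrm{sh}$. So the dominant map $Y\dashrightarrow S$ is constant on the very general fibres of $\psi$, and $\dim S\leq r$.
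\end{proof}

\subsection{Rigidity and integrality}

We regard $G$ as a split group over $\Q$. The following factorization theorem is due to Zuo \cite{Zuo} for projective $U$, and to Jost and Zuo \cite{JZ} in general.

\begin{thm}\label{T:JZ}
Let $k$ be a finite extension of $\Q_\ell$. If $\tau:\pi_1(U)\to G(k)$ is Zariski dense and unbounded, then $d(\tau)\leq\rk G$.
\end{thm}

\begin{lemma}\label{L:rigid}
Let $\rho:\pi_1(U)\to G$ be Zariski dense with $d(\rho)>\rk G$. Then the traces of $\Ad\rho$ are algebraic integers, and $\rho$ is rigid.
\end{lemma}

\begin{proof}
The representation is defined over a finitely generated field. If a trace $t$ is not an algebraic integer, this field has an embedding in a finite extension of some $\Q_\ell$ for which $|t|>1$. We obtain an unbounded Zariski dense representation with the same kernel as $\rho$. This contradicts Theorem \ref{T:JZ}.

Let $\mathcal R$ be an irreducible component of $\mathrm{Hom}(\pi_1(U),G)$ through $\rho$. A very general $\rho'\in\mathcal R$ is Zariski dense, since this is an open condition, and it satisfies $\ker\rho'\subset\ker\rho$. So $d(\rho')>\rk G$, and the traces of $\Ad\rho'$ are algebraic integers. It follows that the trace functions are constant on $\mathcal R$. Hence $\Ad\rho'\simeq\Ad\rho$. By Zariski density an intertwining map normalizes $\Ad G$, so $\rho'$ and $\rho$ differ by an automorphism of $G$. As $G$ has finite index in its automorphism group, $\mathcal R$ is the closure of a single conjugacy class of Zariski dense representations. Such a class is closed, so $\mathcal R$ is the class of $\rho$.
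\end{proof}

\subsection{Proof of Theorem \ref{THM:D}}

One has $h^\vee>\rk G$ for every simple group. Each conjugate $\rho^\sigma$, with $\sigma\in\Aut(\C)$, is Zariski dense and has the same kernel as $\rho$. By Lemma \ref{L:rigid} and (H3), it has a Hodge grading. By Proposition \ref{P:legendre}, the level of this grading is at most one.

Being rigid, $\rho$ can be conjugated into $G(\overline\Q)$. So the traces of $\Ad\rho$ generate a number field $K$. This field is totally real, because every $\rho^\sigma$ preserves a real form. Since the traces lie in $\mathcal O_K$, Vinberg's theorem on rings of definition \cite{Vin} provides a $\rho$-invariant $K$-form $\g_K$ of $\g$ and a $\rho$-invariant $\mathcal O_K$-lattice in it. Let $\mathbf G$ be the adjoint $K$-group with Lie algebra $\g_K$. The image of $\rho$ lies in an arithmetic subgroup of $\mathbf G(K)$.

For each real place $\sigma$, the algebra $\g_K\otimes_\sigma\R$ is the unique real form preserved by $\rho^\sigma$. It is therefore compact or of Hermitian type, and the Hodge grading is a $\rho^\sigma$-equivariant holomorphic map $\tilde U\to\B_\sigma$. Not all of these real forms are compact, since the image of $\rho$ is infinite.

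Choose a torsion free subgroup $\Gamma$ of finite index in the arithmetic group, contained in the identity component at each real place. Let $U'\to U$ be the cover corresponding to $\rho^{-1}(\Gamma)$. The product of the maps above descends to a holomorphic map
\[
\Psi:U'\longrightarrow\Big(\prod_\sigma\B_\sigma\Big)\Big/\Gamma ,
\]
which is algebraic by Borel's theorem \cite{Bor}. By construction, $\rho$ and its Hodge grading are pulled back from the factor given by the inclusion $K\subset\C$. \qed

\subsection{Proof of Theorem \ref{THM:C}}

Pass to a finite \'etale cover on which the monodromy lies in $\Aut^0(\B)$. It is enough to treat each irreducible factor of $\B$ separately, and then to take the product of the resulting Shimura varieties. So let $\B$ be irreducible of dimension $p$, and let $\rho:\pi_1(U)\to G$ be the monodromy. It is Zariski dense by Lemma \ref{L:dense}.

Bounded holomorphic functions on a quasi-projective manifold are constant. So the developing map is constant along any subvariety with finite monodromy, and the general fibres of $\mathrm{sh}$ lie in leaves of $\F$. Thus $d(\rho)\geq p$, and $\F$ is algebraically integrable if equality holds.

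Suppose that $d(\rho)\geq p+1$. The classification of irreducible domains gives $p+1\geq h^\vee$:
\[
\begin{array}{c|cccccc}
\g_\R&\mathfrak{su}(a,b)&\mathfrak{sp}(2m,\R)&\mathfrak{so}^*(2m)&\mathfrak{so}(2,m)&\mathfrak e_{6(-14)}&\mathfrak e_{7(-25)}\\ \hline
p&ab&m(m+1)/2&m(m-1)/2&m&16&27\\
h^\vee&a+b&m+1&2m-2&m&12&18
\end{array}
\]
So Theorem \ref{THM:D} applies. The developing map is a Hodge grading of $\rho$. By uniqueness, it is the component of the lift of $\Psi$ given by the inclusion $K\subset\C$. Therefore $\F$ and its transverse structure are pulled back from the corresponding tautological foliation. \qed

\begin{rem}\label{R:sharp}
The Lauricella systems of rank $r$ on $M_{0,r+2}$, with real exponents in the hyperbolic range, have an \'etale period map to the ball of dimension $r-1$ \cite{DM}. So their projective monodromy is Zariski dense in $\mathrm{PGL}_r$ and has $d(\rho)=r-1$. For very general exponents it has transcendental traces, and it does not come from a Shimura variety. Proposition \ref{P:legendre} is sharp too: for the family of quintic threefolds one has $G=\mathrm{PSp}_{204}$, $h^\vee=103$ and $d(\rho)=101$.
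\end{rem}

\section{Transverse K\"ahler--Einstein metrics}\label{S:KE}

In this section $X$ is projective of dimension $n=p+q$, with $p,q\geq1$, and $\F$ is a foliation of codimension $p$ for which \eqref{E:model} holds on $X$. Since $\nu(P)\leq\nu(L)\leq p$, we have $P^{p+1}\equiv0$.

\begin{prop}\label{P:KE}
The class $P$ contains a closed positive current $T$ which is basic for $\F$ and which, on a dense Zariski open set, is a real analytic transverse K\"ahler--Einstein metric of negative Ricci curvature.
\end{prop}

\subsection{Basic currents}

Let $\omega\in H^0(X,\Omega^p_X\otimes L^{-1})$ define $\F$, and let $\theta\in P$ be a smooth form. Choose a singular metric on $L$ whose local weights $\varphi_0$ satisfy $dd^c\varphi_0=\theta+[N]$. Then
\[
\Omega=i^{p^2}e^{\varphi_0}\,\omega\wedge\overline\omega
\]
is a global continuous positive $(p,p)$-form.

Let $u$ be $\theta$-plurisubharmonic and put $\varphi=\varphi_0+u$. Demailly's theorem \cite{Dem02} asserts that $\partial\omega=-\partial\varphi\wedge\omega$. Near a smooth point of $\F$ we may take $\omega=dz_1\wedge\dots\wedge dz_p$, and then $\varphi$ depends only on $z_1,\dots,z_p$. It follows that $N$ is invariant and that $\theta+dd^cu$ is basic.

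\begin{lemma}\label{L:bott}
The current $\mu=e^u\Omega$ is closed, and $\theta\wedge\mu$ is exact.
\end{lemma}

\begin{proof}
The current $\mu$ has bounded coefficients. The current $\beta=d^c(e^u)\wedge\Omega$ has $L^2$ coefficients, because $e^u$ is bounded and quasi-plurisubharmonic. Near a smooth point of $\F$, the current $\mu$ is basic of top degree, hence closed. There $u$ is the difference of a basic function and a smooth potential $\phi$ of $\theta$. So $\beta=-d^c\phi\wedge\mu$ and $d\beta=-\theta\wedge\mu$.

The set $\Sing\F$ has real codimension at least four, so it admits cut-off functions whose gradients tend to zero in $L^2$. Both identities therefore hold on $X$.
\end{proof}

\subsection{A collapsing limit}

Let $\alpha$ be the Fubini--Study form of an embedding of $X$. Then $\alpha^q$ is the average of the currents $[Z]$ over the linear sections $Z\subset X$ of dimension $p$. Put $dV=\Omega\wedge\alpha^q$ and $v=P^p\cdot\alpha^q>0$.

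We write $T_{ac}$ for the absolutely continuous part of a current $T$. A closed positive current $S$ in a nef class on a compact K\"ahler manifold of dimension $p$ satisfies $\int S_{ac}^p\leq\{S\}^p$ \cite[Theorem 4.1]{Bou}. If $T\in P$ is positive, it is basic, so the formation of $T_{ac}$ commutes with restriction to transversals. Hence, for every smooth linear section $Z$ which is generically transverse to $\F$,
\begin{equation}\label{E:mass}
\int_ZT_{ac}^p\leq v,\qquad\text{and so}\qquad\int_XT_{ac}^p\wedge\alpha^q\leq v .
\end{equation}

\begin{lemma}\label{L:weak}
There is a $\theta$-plurisubharmonic function $u$ such that $\int_Xe^udV=v$ and such that $T=\theta+dd^cu$ satisfies $T_{ac}^p=e^u\Omega$.
\end{lemma}

\begin{proof}
Choose smooth positive volume forms $dV_\eps\geq dV$ which converge uniformly to $dV$. By the theorem of Aubin and Yau there are K\"ahler forms $\gamma_\eps=\theta+\eps\alpha+dd^cu_\eps$ with
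\[
\gamma_\eps^n=\tbinom np\,\eps^qe^{u_\eps}dV_\eps .
\]
As $P^{p+1}\equiv0$, the integral $\int e^{u_\eps}dV_\eps$ tends to $v$. By compactness of normalized quasi-plurisubharmonic functions, $\sup u_\eps$ stays bounded. Along a sequence, $u_\eps$ converges in $L^1$ and almost everywhere to a $\theta$-plurisubharmonic function $u$, and $\int e^udV=v$.

Outside $\Sing\F\cup\Supp N$, let $E$ be the $\alpha$-orthogonal complement of $T_\F$. For a semipositive $(1,1)$-form $\gamma$ define
\[
a(\gamma)=\frac{\gamma^p|_E}{\Omega|_E},\qquad b(\gamma)=\frac{\Omega\wedge\gamma^q}{dV}.
\]
Fischer's inequality for the determinant of a positive block matrix gives $\gamma^n\leq\binom np a(\gamma)b(\gamma)\,dV$. Put $b_\eps=\eps^{-q}b(\gamma_\eps)$. Then
\begin{equation}\label{E:ab}
a(\gamma_\eps)\geq e^{u_\eps}b_\eps^{-1},\qquad
\int_Xb_\eps e^udV=\eps^{-q}\{e^u\Omega\}\cdot(P+\eps\alpha)^q=v,
\end{equation}
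where the last equality comes from Lemma \ref{L:bott}.

Let $g(t)=\min(t^{-1/p},3)$ and $\delta(t)=g(t)-1-(1-t)/p$ for $t>0$. The function $\delta$ is non-negative, and it is bounded away from zero outside any neighborhood of $t=1$. Passing to a subsequence, we may assume that $g(b_\eps)$ has a weak-$*$ limit $c$ in $L^\infty$. By \eqref{E:ab},
\begin{equation}\label{E:defect}
\int_Xc\,e^udV=v+\lim\int_X\delta(b_\eps)\,e^udV\geq v .
\end{equation}

We also have $a(\gamma_\eps)^{1/p}\geq g(b_\eps)e^{u_\eps/p}$. Locally, $a(\gamma)^{1/p}$ is the infimum of a countable family of positive linear functions of $\gamma$ with smooth coefficients, by the inequality of arithmetic and geometric means. Each of the resulting linear inequalities passes to the weak limit $T$ of $\gamma_\eps$, and then to absolutely continuous parts. Thus $a(T_{ac})\geq c^pe^u$ almost everywhere.

Since $T$ is basic, $T_{ac}^p=a(T_{ac})\,\Omega$. From \eqref{E:mass} and Jensen's inequality we get
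\[
v\geq\int_Xa(T_{ac})\,dV\geq\int_Xc^pe^udV\geq v^{1-p}\Big(\int_Xc\,e^udV\Big)^p .
\]
So equality holds in \eqref{E:defect}. Hence $b_\eps\to1$ in measure and $c=1$. Finally $a(T_{ac})\geq e^u$, and both sides have integral $v$.
\end{proof}

\subsection{Proof of Proposition \ref{P:KE}}

Let $u$ and $T$ be given by Lemma \ref{L:weak}. We prove the regularity of $T$ on linear sections.

On the set of smooth linear sections which are generically transverse to $\F$ and not contained in $\Supp N$, consider the function $Z\mapsto\int_Ze^u\Omega$. It is at most $v$ by \eqref{E:mass}, and its average is $v$. It is also upper semicontinuous. So it is identically equal to $v$.

Fix such a section $Z$. The non-pluripolar product $\langle(T|_Z)^p\rangle$ of \cite{BEGZ} dominates $e^u\Omega$. To see this, work in transverse coordinates, where $(dd^c\varphi)_{ac}^p=e^\varphi d\lambda$ for a Lebesgue measure $d\lambda$. Let $\varphi_j\downarrow\varphi$ be the usual convolutions. As $\det^{1/p}$ is concave and $e^{\varphi/p}$ is plurisubharmonic, we have $(dd^c\varphi_j)^p\geq e^\varphi d\lambda$. Therefore $(dd^c\max(\varphi_j,-k))^p\geq\mathbf 1_{\{\varphi>-k\}}e^\varphi d\lambda$, and we let $j$ and then $k$ tend to infinity.

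The total mass of $\langle(T|_Z)^p\rangle$ is at most $v$. So $u|_Z$ is a solution with full mass of
\begin{equation}\label{E:MA}
\langle(\theta+dd^cu)^p\rangle=e^u\,\Omega|_Z
\end{equation}
in the nef and big class $P|_Z$. Such a solution is unique, by the comparison principle \cite[Corollary 2.3]{BEGZ}.

We recall why it is smooth on a Zariski open set, following \cite[\S5]{BEGZ}. Write $\Omega|_Z=f\alpha^p$. The function $f$ is the product of a smooth positive function and of powers $|s_i|^{2a_i}$, $a_i>0$, of norms of holomorphic sections. Replacing $|s_i|^2$ by $|s_i|^2+\eps$, we get smooth positive functions $f_\eps\leq C$ with $dd^c\log f_\eps\geq-C\alpha$. Let $\eta_\eps=\theta+\eps\alpha+dd^cw_\eps$ be the K\"ahler form on $Z$ with $\eta_\eps^p=e^{w_\eps}f_\eps\alpha^p$. As before, $\sup w_\eps$ is bounded.

Write $P|_Z$ as the sum of an ample class and an effective $\R$-divisor $D_Z$. This gives a function $\psi\leq0$, with logarithmic poles along $D_Z$ and smooth elsewhere, such that $\theta+dd^c\psi\geq C^{-1}\alpha$. The maximum principle gives $w_\eps\geq\psi-C$. For $A$ large, the Aubin--Yau inequality reads
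\[
\Delta_{\eta_\eps}\big(\log\tr_\alpha\eta_\eps-A(w_\eps-\psi)\big)\geq\tr_{\eta_\eps}\alpha-C ,
\]
and it yields $\tr_\alpha\eta_\eps\leq Ce^{-A\psi}$. By the Evans--Krylov theorem, a subsequence of $w_\eps$ converges smoothly on $\{f>0\}\setminus\Supp D_Z$. By dominated convergence the limit is a solution of \eqref{E:MA} with full mass. So it is $u|_Z$.

For general $Z$, the divisor $D_Z$ can be chosen to vary algebraically: apply Kodaira's lemma to the generic fibre of the universal linear section. The sets $\{f>0\}\setminus\Supp D_Z$ then cover a dense Zariski open subset $U$ of $X\setminus(\Sing\F\cup\Supp N)$. Near a point of $U$, the function $\varphi$ depends only on the transverse coordinates. It is smooth and satisfies $(dd^c\varphi)^p=e^\varphi d\lambda$. This is the K\"ahler--Einstein equation with negative constant, and its smooth plurisubharmonic solutions are real analytic. \qed

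\section{Foliations without first integrals}\label{S:dense}

We keep the notation of Section \ref{S:KE}.

\begin{prop}\label{P:sym}
Let $U\subset X\setminus\Sing\F$ be a dense Zariski open set on which $T$ is a real analytic transverse K\"ahler--Einstein metric. If $\F$ has no non-constant real analytic first integral on $U$, then $\F$ is transversely symmetric on $U$.
\end{prop}

\begin{proof}
Let $R$ be the curvature of the transverse metric. A polynomial in $R,\nabla R,\dots,\nabla^kR$ which is invariant under $\mathrm U(p)$ is a real analytic first integral, so it is constant. Invariant polynomials separate the orbits of a compact group. Hence any two points of $U$ have unitary transverse frames in which all the tensors $\nabla^kR$ agree. By analyticity, any two germs of transversals in $U$ are holomorphically isometric.

By a theorem of Spiro \cite{Spi}, a locally homogeneous Riemannian manifold with non-positive Ricci curvature is locally isometric to a homogeneous one. Let $D$ be the simply connected homogeneous model of the transversals. The parallel complex structure extends to $D$. It is preserved by the identity component of the isometry group, because the Ricci tensor is non-degenerate.

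By the theorem of Dorfmeister and Nakajima \cite{DN}, a simply connected homogeneous K\"ahler manifold is biholomorphic to the product of a homogeneous bounded domain, an affine space and a flag manifold. The Schwarz lemma for volume forms rules out the last two factors, since the Einstein constant is negative. So $D$ is a homogeneous bounded domain with its complete K\"ahler--Einstein metric. Its local holomorphic isometries extend to automorphisms. Thus $\F$ is defined on $U$ by local submersions to $D$ which differ by elements of $\Aut(D)$.

By Hano's theorem \cite{Han}, a bounded domain with a transitive unimodular Lie group of automorphisms is symmetric. It remains to show that $\Aut(D)$ is unimodular. Fix $o\in D$. Its stabilizer is compact, so the formula $h(g\cdot o)=\log|\det\Ad g|$ defines a function on $D$. The form $dh$ is invariant, and hence has constant length. The divergence of an invariant vector field on $D$ is minus the trace of the adjoint action of any element of the Lie algebra which represents it at $o$. This gives
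\[
\Delta h=-|dh|^2 .
\]

Let $Z$ be a general linear section, and let $Z^\circ\subset Z\cap U$ be the complement of a divisor, chosen so that $Z^\circ$ is transverse to $\F$. Then $(Z^\circ,T)$ is a K\"ahler manifold of finite volume, locally modelled on $D$, and $dh$ is a global $1$-form on it.

Choose a quasi-plurisubharmonic function $\sigma\leq-2$ on $Z$, smooth on $Z^\circ$ and with logarithmic poles along its complement. The current $\langle(T|_Z)^{p-1}\rangle$ is closed and positive on $Z$. Apply Stokes' formula to this current and to the smooth functions $\log(-\log(e^\sigma+\eps))$, and let $\eps$ tend to zero. We obtain
\[
\int_{Z^\circ}\sigma^{-2}\,d\sigma\wedge d^c\sigma\wedge T^{p-1}<\infty .
\]
Let $\xi:\R\to[0,1]$ be smooth, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. The functions $\chi_j=\xi(\log(-\sigma)-j)$ have compact support in $Z^\circ$ and tend to $1$, and the estimate above shows that $\|d\chi_j\|_{L^2}\to0$. Therefore
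\[
|dh|^2\int_{Z^\circ}\chi_j\,T^p=-\int_{Z^\circ}\chi_j\,\Delta h\;T^p=\int_{Z^\circ}\langle d\chi_j,dh\rangle\,T^p\longrightarrow0 .
\]
So $dh=0$, and $\Aut(D)$ is unimodular.
\end{proof}

\subsection{Proof of Theorem \ref{THM:A}}

The statement is birational, so we may assume that \eqref{E:model} holds on $X$. If $p=\dim X$, we are in case (1). Otherwise let $U$ be given by Proposition \ref{P:KE}, and suppose that (1) fails on every dense Zariski open set. By Proposition \ref{P:sym}, the foliation is transversely symmetric on $U$, and Theorem \ref{THM:C} applies.

If $\B_0$ were not a point, the pull-back of $\F$ to a finite cover would have a non-constant rational first integral. The coefficients of its minimal polynomial over $\C(X)$ would be rational first integrals of $\F$, not all constant, and (1) would hold. So $\B=\B_1$, which is (2).

For the last assertion, a dense leaf meets every dense Zariski open set in a connected dense subset. So it excludes (1). \qed

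\subsection{Proof of Theorem \ref{THM:B}}

By Demailly's theorem \cite{Dem02}, every closed positive current in $c_1(L)$ is basic. The upper level sets of its Lelong numbers are then closed proper subsets of $X$ which are unions of leaves. So they are empty, and $L$ is nef by \cite{Dem92}. Thus \eqref{E:model} holds on $X$ with $P=c_1(L)$ and $N=0$.

Let $T$ be given by Proposition \ref{P:KE}. As $T$ is basic, the set where it is a real analytic transverse K\"ahler--Einstein metric is a non-empty open union of leaves. Its complement is a closed union of leaves, and so it is empty. We may therefore apply Proposition \ref{P:sym} and Theorem \ref{THM:C} with $U=X$. As in the preceding proof, $\B_0$ is a point. \qed

\end{document}
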